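\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,bm,url}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tc}{T_{\mathrm{coal}}}
\newcommand{\Zc}{Z_{\mathrm{coal}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{The coalescence exponent in Poissonian coloring, and the dimension and Minkowski content of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
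\maketitle

\begin{abstract}
Random points fall one after another in $\Reals^d$, $d\ge2$, and each copies the color of the nearest earlier point. The boundary between the limit regions is known to have Hausdorff dimension strictly between $d-1$ and $d$. We prove that the distance at which two lines of descent merge has tail asymptotic to $cr^{-\gamma}$, and that the boundary has the non-random dimension $d-\gamma$. In the plane this confirms conjectures of Aldous. Moreover the $(d-\gamma)$-dimensional Minkowski content of the boundary exists almost surely, as a measure supported on the whole boundary. The connected components having more than one point form a set of strictly smaller dimension, so the boundary is not a countable union of curves. This answers a question of Basdevant, Blanc, Curien and Singh.
\end{abstract}

\section{Introduction}

Start with $k\ge2$ distinct seeds of different colors in the cube $[0,1]^d$, where $d\ge2$. Add independent uniform points one at a time, under the rule
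\begin{quote}
a new point takes the color of the nearest point already there.
\end{quote}
We call this the \emph{elementary model}. Its \emph{boundary} is the set of locations all of whose neighborhoods eventually receive two different colors.

Aldous \cite{A} studied a self-similar version on the whole plane. His main theorem says that the empirical measure of each color converges to Lebesgue measure on a random measurable set. He conjectured that the boundaries of these sets have a non-random dimension, and that the meeting distance of two lines of descent has a tail exponent $\gamma$. He also gave a heuristic identifying the dimension as $2-\gamma$. Basdevant, Blanc, Curien and Singh \cite{BBCS} have since proved that the dimension lies strictly between $d-1$ and $d$, leaving open whether it is non-random. We prove Aldous's predictions in every dimension $d\ge2$, with exact first-order asymptotics both for the tail and for the size of the boundary.

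\subsection{Notation and statement of results}

Let $\bm\Xi$ be the Poisson point process (PPP) on $\Reals\times\Reals^d$ with mean measure $e^t\,dt\,dz$. A point $(t,z)$ is a \emph{particle} born at time $t$ at position $z$, and we usually identify a particle with its position. Its \emph{parent} is the nearest particle born earlier. Its \emph{line of descent}, or just \emph{line}, consists of itself, its parent, its parent's parent, and so on. Its \emph{time-$t$ ancestor} is the first member of the line born by time $t$.

For $\zeta$ born by time $t$, the \emph{region} $A(t,\zeta)$ is the closure of the set of particles whose time-$t$ ancestor is $\zeta$. A \emph{coloring at time $t$} gives arbitrary colors to the particles born by time $t$; later particles inherit the color of their parent. The \emph{boundary} $\Gamma$ of the coloring is the set of points lying in two regions of different colors. If $\zeta$ is red and all the others are blue, $\Gamma$ is the topological boundary of the compact set $A(t,\zeta)$ (see section \ref{sec:support}). Write $F$ for the boundary when the particles born by time $0$ all have different colors.

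As in \cite[section 3.1]{A}, fix $z^1\ne z^2$ and $t_0\ge0$, and condition on there being particles at $z^1$ and $z^2$, born by times $t_0$ and $0$ respectively. Write $-\Tc$ and $\Zc$ for the birth time and position of the first particle common to their lines.

\begin{Theorem}\label{T:exponent}
For each $d\ge2$ there is a constant $\gamma\in(0,1)$ with the following properties.\\
(a) For some $c_0,\beta>0$,
\[ \Pr(\dist(0,F)<\eps)=c_0\,\eps^\gamma\,(1+O(\eps^\beta))\quad\mbox{as }\eps\downarrow0 . \]
(b) For some $c_1,c_2\in(0,\infty)$ depending on $(z^1,z^2,t_0)$,
\[ \Pr(\Tc>t)\sim c_1e^{-\gamma t/d},\qquad \Pr(|\Zc|>r)\sim c_2r^{-\gamma}\quad\mbox{as }t,r\to\infty . \]
\end{Theorem}

Set $D=d-\gamma$ and $\Gamma^\eps=\{z:\dist(z,\Gamma)<\eps\}$, and define a measure by
\[ \MM_\eps(\cdot)=\eps^{-\gamma}\Leb(\Gamma^\eps\cap\cdot) . \]

\begin{Theorem}\label{T:dim}
Almost surely, (a) and (b) hold for every $t$ and every coloring at time $t$.\\
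(a) As $\eps\downarrow0$, $\MM_\eps$ converges vaguely to a locally finite measure $\MM$ whose support is $\Gamma$.\\
(b) For every bounded open $U$ meeting $\Gamma$, the Hausdorff and box dimensions of $\Gamma\cap U$ equal $D$.\\
(c) In the elementary model, with any seeds, the boundary $\Gamma$ almost surely has Hausdorff and box dimensions $D$, and $\eps^{-\gamma}\Leb(\Gamma^\eps)$ converges almost surely to a limit in $(0,\infty)$.
\end{Theorem}

Call a connected set \emph{non-trivial} if it has more than one point.

\begin{Theorem}\label{T:dust}
There is a constant $D'<D$ such that almost surely, for each boundary $\Gamma$ in Theorem \ref{T:dim}, the union of the non-trivial components of $\Gamma$ has Hausdorff dimension at most $D'$. In particular a non-empty $\Gamma$ is not a countable union of connected sets.
\end{Theorem}

In outline, we follow the lines of descent from a small ball backwards through a geometric sequence of scales. This gives a Markov chain, killed when the lines have all merged (section \ref{sec:chain}). The main work is to show that its kernel has a spectral gap (section \ref{sec:gap}). By inserting particles we steer two surviving lines into a standard position, called a gate, and we steer them from a gate to prescribed targets. The steering may fail when an unusually old particle is nearby. Across a scale ratio $L$ that has probability about $L^{-d}$, which is negligible against the easy lower bound $cL^{-1}$ for survival. Section \ref{sec:proofs} deduces the theorems.

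\subsection{Earlier work and related methods}

Preater \cite{P} studied the model independently of \cite{A}. He proved that the boundary is Lebesgue-null, and that islands of one color can form inside another. Since the boundary is null, our regions agree up to null sets with those of \cite{A}. Aldous proved a bound of the form $\Pr(\Tc>t)\le Ce^{-ct}$; the predictions described above are in \cite[sections 1.1, 3.1 and 5.3]{A}. Our chain is a coarser relative of his ``excluded area'' process.

The closest result is the inequality $d-1<\dim_H\Gamma<d$ of \cite{BBCS}. That paper asks for a zero--one law for the dimension, which Theorem \ref{T:dim} supplies. It also asks whether the planar boundary is a countable union of curves, which Theorem \ref{T:dust} answers negatively. Its lower bound adapts the Aizenman--Burchard method, whereas here $D>d-1$ comes out of the proof of Theorem \ref{T:dust}. We do not assume the results of \cite{A,BBCS,P}, but the path-counting in Lemma \ref{L:local} follows \cite[Lemma 2.1]{BBCS} and a similar argument in \cite{P}. For the model on trees see \cite{BS}.

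Several general ideas are borrowed. Obtaining a spectral gap for a killed chain from drift, minorization and Harnack inequalities is the scheme of \cite{BCGM,CV}; we give a direct argument using Nummelin's splitting \cite{N}. The route from an exponent to a dimension, via separation and second moments, is that of Lawler \cite{L}. The route from a sharp one-point estimate to Minkowski content is that of Lawler and Rezaei \cite{LR}. The analog of Theorem \ref{T:dust} for fractal percolation is due to Broman, Camia, Joosten and Meester \cite{BCJM}.

\section{Exploring lines of descent}\label{sec:chain}

\subsection{A uniform bound on displacement}

It helps to measure age as a length. A particle born at time $t$ has \emph{height} $e^{-t/d}$, so a parent is the nearest higher particle. Some notation:
\begin{itemize}
\item $B(z,r)$ is the closed ball, $B(r)=B(0,r)$, and $\be$ is a fixed unit vector.
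\item $\ZZ_h$ is the set of particles of height at least $h$, a PPP of rate $h^{-d}$. Their positions and heights generate the $\sigma$-field $\FF_h$.
\item The \emph{$h$-ancestor} of a particle is the first member of its line in $\ZZ_h$.
\item $F_h$ is the boundary when the particles of $\ZZ_h$ all have different colors. So $F_1=F$, and $F_h$ grows as $h$ decreases.
\item The \emph{search ball} of a particle is the closed ball centered at it with its parent on the boundary. The search balls of a line \emph{below $h$} are those of its members of height less than $h$.
\end{itemize}
Multiplying all positions and heights by one constant preserves the law of $\bm\Xi$. Given the positions in $\ZZ_h$, the heights are independent, and each exceeds $ah$ with probability $a^{-d}$ for $a\ge1$. When we prescribe some positions, ties in distance are broken lexicographically. The constants $c,C\in(0,\infty)$ may change from line to line.

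\begin{Lemma}\label{L:local}
There is a function $\chi\ge1$ of $\bm\Xi$, with $\Pr(\chi>R)\le Ce^{-c\sqrt R}$, having the following property. Replace the particles in $B(1)$ by any particles in $B(1)$, so that heights remain distinct and only finitely many in $B(1)$ exceed each positive level. Then every line starting in $B(1)$ has a $1$-ancestor, and its search balls below $1$ lie in $B(\chi)$.
\end{Lemma}

\begin{proof}
For integers $m\ge1$ and $k\ge0$ put
\[ m_k=m(k+1),\quad \ell_k=m_k2^{-k},\quad n_k=\lceil C'm_k^d\rceil,\quad R=C''m^{d+1}, \]
with $C',C''\ge1$ chosen below. \emph{Layer $k$} consists of the particles with heights in $[2^{-k-1},2^{-k})$. Say $m$ is good if for every $k$, in the unmodified process,

(i) every ball of radius $\ell_k$ centered in $B(2R)$ meets $\ZZ_{2^{-k}}$;

(ii) there is no sequence of $n_k$ particles of layer $k$, starting in $B(R)$, with increasing heights and successive distances at most $2\ell_k$.

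\noindent
By covering, (i) fails with probability at most $C(R2^k)^d\exp(-cm_k^d)$. The mean number of sequences in (ii) is at most $C(R2^k)^d(Cm_k^d)^{n_k-1}/n_k!$, which is at most $C(R2^k)^de^{-n_k}$ if $C'$ is large. Summing over $k$, the chance that $m$ is not good is at most $C\exp(-cm^d)$.

Suppose $m$ is good, and modify the process. For a particle of layer $k$ at $z\in B(R)\setminus B(1)$, the ball $B(z+\ell_kz/|z|,\ell_k)$ misses $B(1)$. By (i) the parent is therefore within distance $2\ell_k$. Similarly a particle in $B(1)$ of height less than $1$ has its parent within distance $2+2m$. So each excursion of a line outside $B(1)$ starts in $B(3+2m)$. By (ii), as long as it stays in $B(R)$ and below height $1$, its steps have total length at most $\sum_k2\ell_kn_k\le Cm^{d+1}$, with $C$ independent of $C''$. For large $C''$ all the search balls thus lie in $B(R)$. Heights increase along the line, so it reaches height $1$ in finitely many steps. Take $\chi$ to be the value of $R$ for the least good $m$.
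\end{proof}

We record three consequences. First, by scaling and covering, for bounded $U$ and $h\le\delta\le1$,
\begin{equation}\label{local}
\Pr\left(\begin{array}{c}\mbox{every line from $U$ has its search balls below $h$}\\ \mbox{within distance $\delta$ of its starting point}\end{array}\right)\ge1-C_Uh^{-d}e^{-c\sqrt{\delta/h}} .
\end{equation}

Second, the regions at a given time form a locally finite closed cover of $\Reals^d$. They are bounded, by the Borel--Cantelli lemma applied to translates of $\chi$. By connectedness, for any coloring,
\begin{equation}\label{twocolors}
z\in\Gamma^\eps\iff\mbox{two colors occur among particles at distance $<\eps$ from $z$.}
\end{equation}

Third, write $p(\eps)=\Pr(\dist(0,F)<\eps)$. For large $R$, with positive probability no time-$0$ region contains both $0$ and $R\be$. Then every path between these points meets $F$. Covering the segment by $O(1/\eps)$ balls gives
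\begin{equation}\label{apriori}
p(\eps)\ge c\eps,\qquad 0<\eps\le1 .
\end{equation}

\subsection{The exploration chain}

Fix a real $L>1$. Choose a center $z$, a starting height $h_0$, and a \emph{source}. The source will be either the set of particles at distance less than $\eps\le h_0$ from $z$, or the pair in Theorem \ref{T:exponent}(b). Put $h_n=h_0L^n$. Let $r_n$ be the least positive integer such that the \emph{revealed ball} $B(z,r_nh_n)$ contains the source, the search balls below $h_n$ of all lines from the source, and (if $n\ge1$) the previous revealed ball. Let $\eta_n$ be the set of positions of $\ZZ_{h_n}$ in this ball, and $S_n\subseteq\eta_n$ the set of $h_n$-ancestors of the source, both rescaled by $y\mapsto(y-z)/h_n$. Set
\[ X_n=(r_n,\eta_n,S_n) . \]
So a \emph{state} is a triple $\bx=(r,\eta,S)$ with $r$ a positive integer and $S\subseteq\eta\subset B(r)$ finite. Points of $S$ are \emph{marked}. The state is \emph{alive} if $|S|\ge2$, and \emph{dead} otherwise.

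The \emph{information at step $n$} consists of the revealed ball and all particles in it, with heights capped at $h_n$. Whether the search balls below $h$ lie in a given ball can be decided from the particles in that ball with heights capped at $h$. Splitting according to the value of $r_n$, we see that this information determines $X_0,\ldots,X_n$. Given it, the particles outside the revealed ball are still Poisson, and the capped heights are independent with their usual law.

So $(X_n)$ is a Markov chain. Its law $\Pr_\bx$ from $\bx=(r,\eta,S)$ is realized with $z=0$ and $h_0=1$ as follows.
\begin{quote}
Give the points of $\eta$ independent heights with tail $a^{-d}$, $a\ge1$. Add an independent copy of $\bm\Xi$ outside $B(r)$, and follow the lines from $S$.
\end{quote}
Let $P$ be the transition kernel restricted to alive states. We measure the size of a state by $W(\bx)=r^d+|\eta|$.

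\begin{Lemma}\label{L:moments}
For each $j\ge1$ there is $C_j$, not depending on $L$, such that:\\
(a) under $\Pr_\bx$, $\ \|W(X_1)\|_j\le C_j(1+L^{-d}W(\bx))$;\\
(b) if the source lies in $B(z,h_0)$, and $\bm\Xi$ is modified inside that ball with at most $N$ inserted particles of height at least $h_0$, then $\|W(X_0)\|_j\le C_j(1+N)$.
\end{Lemma}

\begin{proof}
Lemma \ref{L:local} at scale $\max(r,L)$ gives $r_1\le2\chi\max(r/L,1)$. The set $\eta_1$ has a Binomial$(|\eta|,L^{-d})$ number of points coming from $\eta$. It has at most $r_1^d\sup_{i\ge1}i^{-d}|\Pi\cap B(i)|$ others, where $\Pi$ is a rate-$1$ PPP, and the supremum has all moments. This gives (a), and (b) is proved in the same way at scale $h_0$.
\end{proof}

\section{The coalescence exponent}\label{sec:gap}

\subsection{Gates}

A \emph{gate} is a state with $r=1$ and $\eta=S=\{a,b\}$, where
\[ a\in B(0.9\be,\,0.01),\qquad b\in B(-0.9\be,\,0.01) . \]
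Let $\nu$ be the law of a gate with $a$ and $b$ independent and uniform. Put $V=W^{20}$. For functions on alive states use the norm $\|f\|=\sup|f|/V$, and for kernels the associated operator norm. Write $\mu f=\int f\,d\mu$, and $\phi\otimes\mu$ for the operator $f\mapsto(\mu f)\phi$. The main result of this section is

\begin{Proposition}\label{P:gap}
For every sufficiently large real $L$ there are $\rho\in[1/L,1)$, $\kappa<1$, a probability measure $\mu\ge c\nu$ with $\mu V<\infty$, and a function $0\le\phi\le CV$ positive on gates, such that $\mu P=\rho\mu$, $\mu\phi=1$ and
\[ \|\rho^{-n}P^n-\phi\otimes\mu\|\le C\kappa^n . \]
\end{Proposition}

We begin by discarding large states and unusual steps. Put
\[ \theta=L^{-5/4},\qquad \CC=\{\mbox{alive }\bx: W(\bx)\le L^{1/10}\} . \]
For large $L$ the gates lie in $\CC$. Outside $\CC$ we have $V\ge L^2$, so for large $L$ Lemma \ref{L:moments}(a) gives
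\begin{equation}\label{large}
PV\le\theta V\mbox{ outside }\CC,\qquad P(V^2)\le\theta V^2+C\mbox{ everywhere.}
\end{equation}
Given $M\ge1$ and $0<\delta<0.01$, define the compact set
\[ \Theta_r=\left\{(u,v):\ r+\delta\le|u|,|v|\le L/4,\ \ \left|\tfrac{u}{|u|}-\tfrac{v}{|v|}\right|\ge\delta\right\} . \]
For $\bx=(r,\eta,S)\in\CC$ let $G$ be the event that, under $\Pr_\bx$,
\begin{itemize}
\item[(G1)] all particles of $\eta$ are lower than $L^{0.9}$, and some particle in $B(L/8)$ is higher than $L^{0.9}$;
\item[(G2)] each pair of distinct particles of $\ZZ_1$ in $B(L/4)\setminus B(r)$ belongs to $\Theta_r$;
\item[(G3)] $W(X_1)\le M$;
\item[(G4)] $\ZZ_L$ misses $B(3)$, and its points in $B(2ML)$ are at mutual distances at least $\delta$.
\end{itemize}
Because $d\ge2$, (G1) fails with probability at most $L^{0.1-1.8}+\exp(-cL^{0.2})$. A Poisson particle of $\ZZ_L$ lies in $B(3)$ with probability at most $CL^{-2}$. These constants do not depend on $L$. Given $L$, the other ways to fail can be made arbitrarily unlikely, uniformly on $\CC$, by taking $M$ large and then $\delta$ small. So we can arrange $\Pr_\bx(G^c)\le L^{-3/2}$. For large $L$, H\"older's inequality and Lemma \ref{L:moments}(a) then give
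\begin{equation}\label{bad}
\Ex_\bx[V(X_1);G^c]\le\|V(X_1)\|_{10}\,L^{-27/20}\le\theta,\qquad\bx\in\CC .
\end{equation}
Fix such $L,M,\delta$. From now on constants may depend on them.

To steer lines we use the following device. A sequence of particles $w_0,\ldots,w_n$ of increasing heights is a \emph{trail} if none of its \emph{step balls} $B(w_i,|w_{i+1}-w_i|)$ contains a particle, outside the sequence, that is higher than $w_0$. For $i<n$ the search ball of $w_i$ then lies in its step ball, and its parent is a later member of the trail. So the line of $w_0$ passes through $w_n$.

\subsection{Reaching a gate}

Two marked particles may be so hemmed in that they must merge before leaving $B(r)$. So we bound the chance of reaching a gate in terms of the room available for escape.

Call $(u,v)\in\Theta_r$ an \emph{exit pair} for $\bx=(r,\eta,S)$ if the finite set $\eta\cup\{u,v\}$ can be ordered by height in such a way that, in this finite system, one marked line first leaves $\eta$ at $u$ and another first leaves $\eta$ at $v$. Let $\ex(\bx)$ be the Lebesgue measure of the set of exit pairs. It is positive for a gate, since pairs near $(1.1\be,-1.1\be)$ qualify.

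\begin{Lemma}\label{L:reach}
There are constants $c_*,C_*>0$ such that the function $s=c_*\ex\cdot1_\CC$ satisfies
\[ P\ge s\otimes\nu,\qquad PV\le\theta V+C_*s . \]
\end{Lemma}

\begin{proof}
Let $\bx\in\CC$. Suppose $G$ occurs and $X_1$ is alive. Two marked lines have different $L$-ancestors. By (G1) both leave $\eta$ no later than they reach those ancestors, so they leave at distinct particles $u$ and $v$. Also by (G1), $|u|,|v|\le2r+L/8\le L/4$, and so $(u,v)\in\Theta_r$ by (G2). Deleting everything except $\eta\cup\{u,v\}$ does not change the lines up to $u$ and $v$, so this is an exit pair. The mean number of exit pairs in $\ZZ_1$ is $\ex(\bx)$. With (\ref{bad}) and (G3) we get
\[ PV(\bx)\le\theta+M^{20}\ex(\bx) . \]
In view of (\ref{large}), it remains to prove $P(\bx,\cdot)\ge c_*\ex(\bx)\nu$.

Take any $(u,v)\in\Theta_r$ and any gate $\{a,b\}$. The open set
\[ \Omega_u=\{w:\ |w-y|>|u-y|\mbox{ for all }y\in B(r)\} \]
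contains the ray $\{tu:t>1\}$ and all $w$ with $|w|\ge L/2$. Join $u$ to $La$, and $v$ to $Lb$, by disjoint polygonal arcs that run radially out to radius $L/2$ and then stay in $\{L/2<|w|<L\}$. Placing points closely along the arcs gives sequences $u,\ldots,La$ and $v,\ldots,Lb$ of distinct points such that
\begin{quote}
the intermediate points lie in $\Omega_u$ and $\Omega_v$ respectively; each step ball of either sequence lies in $\{r<|w|<L\}$ and contains no point of the other sequence.
\end{quote}
These conditions are open in all the points jointly, and do not involve $\eta$. Now $r$ takes finitely many values and $(u,v,a,b)$ ranges over a compact set. So there are $N$ and $c$ such that, in every case, for some $n\le N$ the admissible lists of $n$ intermediate points have volume at least $c$ in $(\Reals^d)^n$.

Suppose $(u,v)$ is an exit pair, and take an ordering that witnesses this. Insert the intermediate points of the first sequence, in order, immediately above $u$, and those of the second immediately above $v$. Put $La$ and $Lb$ on top. Suppose these points and $\eta\cup\{u,v\}$ make up $\ZZ_1\cap B(L)$, in this order, with only $La$ and $Lb$ in $\ZZ_L$.

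A particle $y\in\eta$ that had a parent in the finite system keeps that parent. Indeed, if an intermediate point of the first sequence is higher than $y$, then so is $u$, and $u$ is closer to $y$. The same holds for the second sequence, and $La$, $Lb$ and the particles outside $B(L)$ are too far away. So two marked lines reach $u$ and $v$, and follow trails to $La$ and $Lb$. The search ball of every particle of $\eta$ lies in $B(0.91L+2r)\subset B(L)$, and the step balls also lie in $B(L)$. Hence $X_1$ is the gate $\{a,b\}$.

Finally we bound the probability. With probability at least $c$, all of $\eta$ is lower than $L$ and $\ZZ_L\cap B(L)=\{La,Lb\}$ for some gate, whose conditional law is $\nu$. Given this gate, one value of $n\le N$ serves for a set of exit pairs of measure at least $\ex(\bx)/(N+1)$. So with conditional probability at least $c\ex(\bx)$, the particles in $B(L)\setminus B(r)$ with heights in $[1,L)$ are exactly an exit pair and an admissible list. Their heights and those of $\eta$ are exchangeable, so the required order has probability at least $1/(|\eta|+N+2)!\ge c$.
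\end{proof}

\subsection{Leaving a gate}

We next compare survival from an arbitrary state with survival from a gate. Put
\[ \Lambda_n=\|P^n1\|,\qquad\lambda_n=\nu P^n1 . \]
Let $E_n$ be the event that (G4) holds and two particles of $\ZZ_L\cap B(ML)$ have different $L^{n+1}$-ancestors. It belongs to $\FF_L$. We write $\Pr(E_n)$ for its probability in the unmodified process $\bm\Xi$.

\begin{Lemma}\label{L:leave}
For $n\ge0$ we have $\Lambda_{n+1}\le\theta\Lambda_n+2\Pr(E_n)$ and $\Pr(E_n)\le C\lambda_{n+1}$.
\end{Lemma}

\begin{proof}
Outside $\CC$, (\ref{large}) gives $P^{n+1}1\le\theta\Lambda_nV$. For $\bx\in\CC$, the event $G^c$ contributes at most $\theta\Lambda_n$ to $P^{n+1}1(\bx)$, by (\ref{bad}). If $G$ occurs and $X_{n+1}$ is alive, then $E_n$ occurs and all of $\eta$ is lower than $L$. Given the latter, $\ZZ_L$ with its heights is distributed as in $\bm\Xi$, conditioned to miss $B(r)$. That conditioning event has probability at least $1/2$, and the first inequality follows.

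Now start from a gate $\{a,b\}$. With probability at least $\Pr(E_n)/2$, both $a$ and $b$ are lower than $L$ and $E_n$ occurs. Condition on this and on $\FF_L$. Write $\omega=\ZZ_L\cap B(2ML)$, and let $u,v\in\omega\cap B(ML)$ have different $L^{n+1}$-ancestors. Join $1.1\be$ to $u$, and $-1.1\be$ to $v$, by disjoint polygonal arcs that run radially to radius $2$, then stay in $\{2<|w|<2ML\}$, and meet $\omega$ only at their endpoints. Placing points closely along the arcs gives sequences $a,1.1\be,\ldots,u$ and $b,-1.1\be,\ldots,v$ such that
\begin{quote}
the intermediate points lie outside $B(1)$; each step ball lies in the interior of $B(2ML)$, and contains no point of the other sequence and no point of $\omega\setminus\{u,v\}$.
\end{quote}
Again these conditions are open. The $\delta$-separated subsets of $\{3\le|w|\le2ML\}$ have bounded size, and those of each size form a compact family. So, as in Lemma \ref{L:reach}, with conditional probability at least $c$ the Poisson particles in $B(2ML)$ with heights in $[1,L)$ are exactly the intermediate points of two such sequences, and heights increase along each sequence. Then the lines of $a$ and $b$ follow trails to $u$ and $v$, and $X_{n+1}$ is alive.
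\end{proof}

\subsection{Proof of Proposition \ref{P:gap}}

Define $\rho=\limsup\Lambda_n^{1/n}\le1$. Run the chain from the source of radius $\eps=L^{-n}$ with $h_0=\eps$. By (\ref{twocolors}) and Lemma \ref{L:moments}(b),
\begin{equation}\label{pupper}
p(L^{-n})=\Pr(X_n\mbox{ is alive})\le C\Lambda_n .
\end{equation}
So (\ref{apriori}) gives $\rho\ge1/L\ge2\theta$.

For $0<q<1/\rho$ put $\Lambda(q)=\sum\Lambda_nq^n$ and $\lambda(q)=\sum\lambda_nq^n$, both finite. Lemma \ref{L:leave} gives $\Lambda(q)\le1+\frac12\Lambda(q)+C\lambda(q)$. Since $\lambda(q)\ge1$, we get $\Lambda(q)\le C\lambda(q)$ uniformly in $q$. So the function $U=C_*\lambda(q)^{-1}\sum_nq^nP^n1$ satisfies
\[ 0\le U\le C'V,\qquad\nu U=C_*,\qquad PU\le U/q, \]
with $C'$ independent of $q$. By Lemma \ref{L:reach} the kernel $Q=P-s\otimes\nu$ is non-negative, and
\[ Q(V+U)\le(\theta V+C_*s)+(U/q-C_*s)\le\frac{\theta+C'/q}{1+C'}\,(V+U) . \]
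For $q$ close to $1/\rho$ the last fraction is less than $\rho$. Hence $\|Q^n\|\le C\theta_1^n$ for some $\theta_1<\rho$.

The rest is renewal theory. The series $\RR(q)=\sum q^nQ^n$ and $\psi(q)=q\,\nu\RR(q)s$ are analytic in the complex disc $|q|<1/\theta_1$. Inverting $1-qQ-q\,s\otimes\nu$ gives, for small $q$,
\begin{equation}\label{resolvent}
\sum_nq^nP^n=\RR(q)+\frac{q\,(\RR(q)s)\otimes(\nu\RR(q))}{1-\psi(q)} .
\end{equation}
It follows that $\lambda(q)(1-\psi(q))=\nu\RR(q)1\ge1$ on $(0,1/\rho)$, so $\psi(1/\rho)\le1$. The coefficients of $\psi$ are non-negative. If $\psi(1/\rho)<1$, the right side of (\ref{resolvent}) would be analytic in a disc of radius greater than $1/\rho$, contradicting the definition of $\rho$. So $\psi(1/\rho)=1$.

The coefficient of $q$ in $\psi$ is $\nu s>0$. So $1/\rho$ is a simple zero of $1-\psi$, and is its only zero in $|q|\le1/\rho$. Thus, in a slightly larger disc, (\ref{resolvent}) equals $\phi\otimes\mu/(1-\rho q)$ plus an analytic function. Here $\phi$ and the probability measure $\mu$ are positive multiples of $\RR(1/\rho)s$ and $\nu\RR(1/\rho)$, so that $\phi\ge cs$ and $\mu\ge c\nu$. Cauchy's estimates give the asserted convergence. That in turn gives $\mu P=\rho\mu$ and $\mu\phi=1$.

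Finally, from a gate the chain dies in one step with positive probability, since $b$ may be the parent of $a$. So $\rho=\mu P1<1$. \qed

\subsection{Removing the dependence on $L$}

Define $\gamma\in(0,1]$ by $\rho=L^{-\gamma}$. We have $\Lambda_n\sim\|\phi\|\rho^n$, and $\Pr(E_n)\le p(2ML^{-n})$ by scaling. The first inequality of Lemma \ref{L:leave} therefore gives $p(2ML^{-n})\ge c\rho^n$ for large $n$. Together with (\ref{pupper}) this shows
\begin{equation}\label{asymp}
c\eps^\gamma\le p(\eps)\le C\eps^\gamma,\qquad0<\eps\le1 .
\end{equation}
In particular $\gamma$ does not depend on $L$. The freedom to vary $L$ also excludes oscillation.

\begin{Lemma}\label{L:nonlattice}
Let $g\ge0$ be non-increasing and put $f(R)=R^\gamma g(R)$. Suppose $f(\tau L^n)$ has a finite limit as $n\to\infty$, for every $\tau\ge1$ and every sufficiently large $L$. Then $f(R)$ converges as $R\to\infty$.
\end{Lemma}

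\begin{proof}
We have $f(R')\le(R'/R)^\gamma f(R)$ for $R'\ge R$. Choose $L,L'$ with $\log L/\log L'$ irrational. For any $\tau,\tau'$, the ratios $\tau'L'^{\,n'}/(\tau L^n)$ accumulate at $1$ from both sides as $n,n'\to\infty$. So the limits for $(\tau,L)$ and $(\tau',L')$ agree. Now apply the inequality again, using a fine finite net of $\tau\in[1,L]$.
\end{proof}

For $\eps\le h$ write $h=\eps\tau L^n$ with $1\le\tau<L$. Let $X(z,\eps,h)$ be the $n$'th state of the chain with center $z$, source of radius $\eps$, and $h_0=\tau\eps$.

\begin{Corollary}\label{C:sharp}
There are $c_0,\beta>0$ such that, for every $f$ vanishing on dead states with $|f|\le V$,
\[ \left|(h/\eps)^\gamma\,\Ex f(X(z,\eps,h))-c_0\,\mu f\right|\le C(\eps/h)^\beta . \]
\end{Corollary}

\begin{proof}
The law of $X_0$, restricted to alive states, depends only on $\tau$; call it $\iota_\tau$. Lemma \ref{L:moments}(b) gives $\iota_\tau V\le C$. So Proposition \ref{P:gap} gives the estimate with $\tau^\gamma\iota_\tau\phi$ in place of $c_0$. Take $f$ to be the indicator of the alive states, and apply Lemma \ref{L:nonlattice} to $g(R)=p(1/R)$. This shows that $\tau^\gamma\iota_\tau\phi$ does not depend on $\tau$. It is positive by (\ref{asymp}).
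\end{proof}

The same choice of $f$, with $h=1$, gives the formula in Theorem \ref{T:exponent}(a).

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Coalescence of two lines}

Here we prove Theorem \ref{T:exponent}(b). The conditioning there amounts to inserting two independent particles into $\bm\Xi$. Take them as the source, with center $0$ and $h_0=10\max(1,|z^1|,|z^2|)$. Let $\iota$ be the law of $X_0$ restricted to alive states, so $\iota V<\infty$. With positive probability $\ZZ_1\cap B(h_0)$ consists of two trails along disjoint arcs, from $z^1$ and $z^2$ to points near $\pm0.9h_0\be$, with step balls in $B(h_0)$ and only the final points higher than $h_0$. Then $X_0$ is a gate. So $\iota\phi>0$.

Let $Y$ be either the height of the first common particle or its distance from $0$, in units of $h_0$. For a state with two marked points put
\[ g(\bx,a)=\Pr_\bx(X_1\mbox{ is dead},\ Y>a), \]
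and put $g=0$ for other states. Then $g(\bx,a)\le CV(\bx)\min(1,a^{-d})$. For the distance this follows from $Y\le r_1L$ and Lemma \ref{L:moments}. For the height, if $Y>a\ge L$ then the common particle is the one marked in $X_1$, whose height exceeds $a$ with conditional probability $(L/a)^d$. The same reasoning applies when $X_0$ is dead. So
\[ \Pr(Y>R)=\sum_{n\ge0}\iota P^ng(\cdot,RL^{-n})+O(R^{-d}) . \]
Put $R=\tau L^N$ and $n=N+j$. After multiplication by $R^\gamma$, the term indexed by $j$ is at most $C_\tau\rho^j\min(1,L^{jd})$. This is summable over $j\in\mathbb Z$, because $L^{-d}<\rho<1$. By Proposition \ref{P:gap} and dominated convergence,
\[ R^\gamma\,\Pr(Y>R)\to\tau^\gamma(\iota\phi)\sum_{j\in\mathbb Z}\rho^j\,\mu g(\cdot,\tau L^{-j})\quad\mbox{as }N\to\infty . \]
The limit is positive, since $\mu\ge c\nu$ and $\nu g(\cdot,a)>0$ for small $a$. Lemma \ref{L:nonlattice} now gives both assertions, the height of the common particle being $e^{\Tc/d}$.

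\subsection{Islands}

\begin{Proposition}\label{P:dust}
There is $\gamma'\in(\gamma,d)$ such that the union of the non-trivial components of $F$ almost surely has Hausdorff dimension at most $d-\gamma'$.
\end{Proposition}

\begin{proof}
Write $\Sigma_j=\{z:3-j/10<|z|<3+j/10\}$. Say the step from $X_0$ to $X_1$ \emph{makes an island} if
\begin{quote}
$X_0$ and $X_1$ are gates; the lines from $\Sigma_1$ have their search balls below $L$ in $B(L)\setminus B(1)$; and these lines all have the same $L$-ancestor.
\end{quote}
The definition for later steps is obtained by scaling. This event is part of the information at the end of the step. Its joint law with the new state, given the information at the start, depends only on the old state. So if we also kill the chain whenever it makes an island, we get a Markov chain with a kernel $\widetilde P\le P$.

We claim that from any gate $\{a,b\}$ an island has positive probability. Let $T$ be the following event. Apart from $a$ and $b$, the set $\ZZ_1\cap B(L)$ consists of one particle within $0.01$ of each of the points
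\[ 3\be,\qquad\pm(j+\tfrac12)\be\quad(1\le j\le0.9L-1),\qquad\pm0.9L\be ; \]
heights increase outwards from $a$ and from $b$; and only the two outermost particles are higher than $L$. Then $\Pr_\bx(T)>0$. On $T$ there are two trails and $X_1$ is a gate. The particle $w$ near $3\be$ is the only particle of $\ZZ_1$ in $\Sigma_3$.

As $h\downarrow0$, with probability tending to $1$,

(i) the lines from $\Sigma_1$ have their search balls below $h$ in $\Sigma_2$, by (\ref{local});

(ii) the graph joining points of $\ZZ_h\cap\Sigma_2$ at distance less than $1/10$ is connected.

\noindent
Fix $h$ such that $T$, (i) and (ii) occur together with positive probability. That event is unaffected by permuting the heights of those particles in $\Sigma_3$ whose heights are in $[h,1)$. So with positive probability, in addition, those in $\Sigma_2$ are higher than those in $\Sigma_3\setminus\Sigma_2$, and heights decrease away from $w$ along a spanning tree of the graph. Each particle of $\ZZ_h\cap\Sigma_2$ other than $w$ then has its parent within distance $1/10$, hence in $\Sigma_3$, hence in $\Sigma_2$. So every line from $\Sigma_1$ passes through $w$ and then follows the trail. This proves the claim.

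Since $\mu\ge c\nu$ and $\phi>0$ on gates, the claim gives $\alpha:=\rho^{-1}\mu\widetilde P\phi<1$. By Proposition \ref{P:gap}, for each $j\ge1$,
\[ (\rho^{-1}\widetilde P)^{(2k+1)j}\le(\rho^{-2k-1}P^k\widetilde PP^k)^j\to\alpha^j\,\phi\otimes\mu\quad\mbox{in norm as }k\to\infty . \]
Choose $j$, and then $k$, to make the norm less than $1$. This shows $\|\widetilde P^n\|\le CL^{-\gamma'n}$ for some $\gamma'\in(\gamma,d)$.

Fix $0<\ell<1$, and run the chain from the source of radius $\eps$ about $z$, with $h_0=\eps$. Let $n$ be the largest integer with $6h_n<\ell$. If the step from $X_k$ makes an island, where $k<n$, then the sphere of radius $3h_k$ about $z$ misses $F_{h_{k+1}}\supseteq F$. So if a component of $F$ of diameter greater than $\ell$ comes within distance less than $\eps$ of $z$, the chain survives $n$ steps without making an island. This has probability at most $C_\ell\eps^{\gamma'}$. Within a bounded set, such components can therefore be covered by a family of $\eps$-balls of mean size $O(\eps^{\gamma'-d})$. By Fatou's lemma their union has dimension at most $d-\gamma'$. Let $\ell\downarrow0$.
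\end{proof}

We can now show $\gamma<1$. By the argument for (\ref{apriori}), with positive probability $F$ separates $0$ from $R\be$; by (\ref{asymp}) neither point lies in $F$. If a closed subset of $\Reals^d$ separates two points, then so does one of its components (the Phragm\'en--Brouwer property \cite[Chapter II]{W}). That component meets every small translate of the segment $[0,R\be]$, so its projection along $\be$ contains a $(d-1)$-dimensional ball. Hence
\begin{equation}\label{dims}
d-1\le D':=d-\gamma'<d-\gamma ,
\end{equation}
and the proof of Theorem \ref{T:exponent} is complete.

\subsection{A two-point bound}

\begin{Proposition}\label{P:two}
For $0<\eps\le1$ and $0<|y-z|\le1$,
\[ \Pr(y\in F^\eps,\ z\in F^\eps)\le C\eps^{2\gamma}|y-z|^{-\gamma} . \]
\end{Proposition}

\begin{proof}
Write $\Delta=|y-z|$. If $\Delta\le3\eps$, use (\ref{asymp}). Otherwise run chains $X$ and $X'$ from the sources of radius $\eps$ about $y$ and $z$, with $h_0=\eps$. Let $\sigma$ be the first step at which either revealed ball has radius greater than $\Delta/3$. Then $h_\sigma\le H:=L\Delta$. Let $J_k$ be the event that $\sigma=k$ and (if $k\ge1$) both chains are alive at step $k-1$. If $y,z\in F^\eps$ then some $J_k$ occurs.

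Let $X^*$ be the initial state of a third chain, with the same center and source as $X$ but starting height $H$. Its information determines $J_k$. Given that information, Proposition \ref{P:gap} bounds the probability that $y\in F^\eps$ by $C\Delta^\gamma V(X^*)$; this is trivial if $H\ge1$. So
\begin{equation}\label{twosum}
\Pr(y,z\in F^\eps)\le C\Delta^\gamma\sum_{k:\,h_k\le H}\Ex[V(X^*);J_k] .
\end{equation}
Let $k\ge1$, and condition on the information of both chains at step $k-1$, on the event $\sigma\ge k$. Write $\bar V=V(X_{k-1})+V(X'_{k-1})$. The process is Poisson outside two balls contained in $B(y,H)$. So by Lemma \ref{L:moments}(b) the conditional second moment of $V(X^*)$ is at most $C\bar V^2$.

Each chain up to its exit from the ball of radius $\Delta/3$, and the step at which it exits, are determined by the particles in that ball. The two balls are disjoint, so these data are independent for the two chains. By Lemma \ref{L:moments}(a) and Markov's inequality, using $V\ge r^{40}$, the conditional probability that $\sigma=k$ is at most $C(h_k/\Delta)^{40}\bar V$. The Cauchy--Schwarz inequality and the same independence now give
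\[ \Ex[V(X^*);J_k]\le C(h_k/\Delta)^{20}\left(\Ex[V(X_{k-1})^2;X_{k-1}\mbox{ alive}]\right)^2 . \]
By (\ref{large}), $P^n(V^2)\le\theta^nV^2+C\sum_{j<n}\theta^{n-1-j}P^j1\le C\rho^nV^2$. Hence
\[ \Ex[V(X^*);J_k]\le C(h_k/\Delta)^{20}(\eps/h_k)^{2\gamma} . \]
This also holds for $k=0$, directly from Lemma \ref{L:moments}(b). The sum in (\ref{twosum}) is thus at most $C(\eps/\Delta)^{2\gamma}$.
\end{proof}

\subsection{Convergence of the boundary measures}

In this section and the next, fix an $\FF_1$-measurable coloring of $\ZZ_1$, with boundary $\Gamma\subseteq F$.

\begin{Proposition}\label{P:content}
For each cube $\square$, $\MM_\eps(\square)$ converges almost surely as $\eps\downarrow0$, and $\Ex\sup_{\eps>0}\MM_\eps(\square)<\infty$.
\end{Proposition}

\begin{proof}
Write $I_\eps(z)=\eps^{-\gamma}1_{\{z\in\Gamma^\eps\}}$, and take $\eps'\le\eps\le h\le1/4$. Let $\Psi$ be $\FF_h$-measurable with $|\Psi|\le1$. By (\ref{twocolors}), $z\in\Gamma^\eps$ exactly when the particles marked in $X(z,\eps,h)$ do not all have the same color. Given the information of the chain at height $h$, the law of $\ZZ_h$ with its heights depends only on the state. So
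\[ \Ex[\Psi I_\eps(z)]=\eps^{-\gamma}\,\Ex f(X(z,\eps,h)), \]
where $f$ does not depend on $\eps$, vanishes on dead states, and has $|f|\le1$. Apply Corollary \ref{C:sharp} for $\eps$ and $\eps'$, integrate over $z$, and optimize over $\Psi$:
\begin{equation}\label{means}
\Ex\left|\Ex[\MM_\eps(\square)-\MM_{\eps'}(\square)\mid\FF_h]\right|\le Ch^{-\gamma}(\eps/h)^\beta .
\end{equation}

Next let $I'_\eps(z)$ equal $I_\eps(z)$ if the revealed ball of $X(z,\eps,h)$ has radius at most $\sqrt h$, and $0$ otherwise. Corollary \ref{C:sharp} with $f=V$ on alive states, and Markov's inequality, give $\Ex[I_\eps(z)-I'_\eps(z)]\le Ch^{20-\gamma}$. Given $\FF_h$, the variable $I'_\eps(z)$ depends only on the lower particles in $B(z,\sqrt h)$. So these variables are conditionally independent at distances greater than $2\sqrt h$. By Proposition \ref{P:two},
\[ \Ex\,\mathrm{var}\left(\int_\square I'_\eps(z)\,dz\,\Big|\,\FF_h\right)\le C\int_{|z|\le2\sqrt h}|z|^{-\gamma}dz\le Ch^{1/2} . \]
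Therefore $\Ex|\MM_\eps(\square)-\Ex[\MM_\eps(\square)\mid\FF_h]|\le Ch^{1/4}$, and likewise for $\eps'$. Combine this with (\ref{means}), taking $h$ to be a small power of $\eps$. For some $\beta'>0$ we get
\[ \Ex|\MM_\eps(\square)-\MM_{\eps'}(\square)|\le C\eps^{\beta'},\qquad\eps'\le\eps\le1 . \]
Along $\eps_j=j^{-2/\beta'}$ the increments are summable in $L^1$, which gives both assertions along this sequence. They extend to all $\eps\le1$, because $\eps^\gamma\MM_\eps(\square)$ is monotone and $\eps_{j+1}/\eps_j\to1$. For $\eps>1$ we have $\MM_\eps(\square)\le\Leb(\square)$.
\end{proof}

Using all dyadic cubes, we see that $\MM_\eps$ almost surely converges vaguely to a locally finite measure $\MM$ carried by $\Gamma$. For an open ball $U$ of diameter at most $1$, lower semicontinuity, Fatou's lemma and Proposition \ref{P:two} give
\begin{equation}\label{energy}
\Ex\int_U\int_U|y-z|^{-\alpha}\,\MM(dy)\MM(dz)<\infty,\qquad0<\alpha<D .
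\end{equation}

\subsection{The support of the limit}\label{sec:support}

\begin{Proposition}\label{P:support}
Almost surely the support of $\MM$ is $\Gamma$.
\end{Proposition}

\begin{proof}
We first find a local event that produces mass. For $z\in B(0.01)$ let $N_n(z)$ be the event that $X(z,L^{-n},1)$ is a gate, and that its two particles are the only ones in $\ZZ_1\cap B(2)$. By Corollary \ref{C:sharp} its probability is at least $c\rho^n$ for large $n$. It implies $\dist(z,F)<L^{-n}$. So the variables
\[ Y_n=\rho^{-n}\Leb\{z\in B(0.01):N_n(z)\mbox{ occurs}\} \]
have means bounded below for large $n$, and have bounded second moments by Proposition \ref{P:two}. By the Paley--Zygmund inequality, the event $N=\{\limsup Y_n>0\}$ has some probability $p_0>0$.

Next we find a place for this event to occur. Take differently colored $u,v\in\ZZ_h$ and write $\ell=|u-v|$. Call the pair \emph{clean} if
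\begin{quote}
no particle of $\ZZ_h$ is within $0.49\ell$ of the midpoint; those within $\ell/5$ of $u$ have the color of $u$; and those within $\ell/5$ of $v$ have the color of $v$.
\end{quote}
If a pair is not clean, we can replace one member to get a differently colored pair of length at most $0.99\ell$. Repeating this, we stay within $100\ell$ of the original pair. As $\ZZ_h$ is locally finite, we end at a clean pair. Now let $U$ be a fixed open ball. If it meets $\Gamma$, it contains two particles of different colors. As $h\downarrow0$, $\ZZ_h$ has arbitrarily short differently colored pairs arbitrarily near the segment between them. So for all small $h$ there is a clean pair in $U$.

Condition on $\FF_h$, and suppose there is such a pair. Apply a similarity taking $u$ and $v$ to $1.05\be$ and $-1.05\be$. In the clock $e^t$ the future arrivals form a homogeneous PPP. After shifting and rescaling that clock they form a fresh copy of $\bm\Xi$, in the same order of arrival. With conditional probability $p_0$, the copy satisfies $N$.

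Suppose $N_n(z)$ occurs for the copy. The first two new particles $a,b$ in $B(2)$ are within $0.17$ of $u$ and $v$ respectively. So their true parents are old particles within $0.34<\ell/5$ of $u$ and $v$, and $a$ and $b$ get different colors. In the copy, both have descendants at distance less than $L^{-n}$ from $z$, through search balls inside $B(1.01)$. This ball contains no old particle, because $0.49\ell>1.01$. So they are true descendants, and $\dist(z,\Gamma)<L^{-n}$ in the new coordinates. Thus on $N$ some compact ball in $U$ has $\limsup\MM_\eps>0$, which forces $\MM(U)>0$.

We have shown that, on the event that $U$ meets $\Gamma$,
\[ \Pr(\MM(U)>0\mid\FF_{2^{-j}})\ge p_0\quad\mbox{for all large }j . \]
By L\'evy's zero--one law, $\MM(U)>0$ almost surely on that event. Apply this to all rational balls.
\end{proof}

\noindent{\bf Remark.}
A simpler version of the argument shows that no particle lies on a boundary. At any time after the birth of $\xi$, take a ball centered at $\xi$ with no other particle in it, and rescale it to $B(1)$. Consider the fresh copy of $\bm\Xi$, with $\xi$ inserted. For small $h$, by Lemma \ref{L:local}, with positive probability the lines from $B(h)$ have their search balls below $h$ in $B(1/3)$. With positive conditional probability the particles of $\ZZ_h\cap B(1/3)$ also precede all others in $B(1)$. Then every particle in $B(h)$ descends from $\xi$ through new particles only. By L\'evy's law, for each $t$ all particles in some neighborhood of $\xi$ share its time-$t$ ancestor. So $A(t,\zeta)$ contains no particle with a different ancestor, and its topological boundary is exactly the set of points it shares with other regions.

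\subsection{Finishing the proofs}

\paragraph{The whole space.}
List $\ZZ_1$ by distance from the origin. The colorings given by eventually constant integer sequences form a countable family. On any bounded set, an arbitrary coloring at time $0$ agrees with one of them up to renaming colors. So the vague convergence, the finiteness of the integrals in (\ref{energy}), and Proposition \ref{P:support} hold simultaneously for all colorings at time $0$. By scaling they hold at all integer times, and a coloring at time $t$ is also a coloring at time $\lceil t\rceil$. This proves Theorem \ref{T:dim}(a).

If a bounded open $U$ meets $\Gamma$, then $\MM(U)>0$, and the energy criterion gives $\dim_H(\Gamma\cap U)\ge D$. Since $\MM_\eps$ stays bounded on bounded sets, the upper box dimension is at most $D$. This proves (b). Each $\Gamma$ lies in $F_{2^{-j}}$ for some $j$, so Proposition \ref{P:dust} gives the bound in Theorem \ref{T:dust}, with $D'$ as in (\ref{dims}).

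\paragraph{The elementary model.}
Construct it from the particles of $\bm\Xi$ in the cube, in order of birth. Let $K$ consist of the seeds and the boundary of the cube, and let $O=[0,1]^d\setminus K$. Fix $1<\alpha<1/\gamma$ and put $h_j=2^{-\alpha j}$. By (\ref{local}) and the Borel--Cantelli lemma, almost surely for all large $j$,
\begin{quote}
each particle of $O$ at distance more than $2^{-j-2}$ from $K$ has the same $h_j$-ancestor in the two models.
\end{quote}
On that part of $O$, the colors thus agree with a whole-space coloring of $\ZZ_{h_j}$. So (a) and (b) hold locally in $O$.

Every seed has a child. Indeed, take a ball about the seed with no other point in it. The next point to land there lands within a third of the radius with probability at least $3^{-d}$, and is then a child; this trial can be repeated indefinitely. So the connected open set $O$ contains two colors, and meets $\Gamma$. Hence $\dim_H\Gamma\ge D$ and $\MM(O)>0$.

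It remains to control the mass near $K$. Let $O_j$ be the set of $z\in O$ with $2^{-j-1}<\dist(z,K)\le2^{-j}$. For large $j$ and $\eps\le2^{-j-2}$ we have $\Gamma^\eps\cap O_j\subseteq F_{h_j}^\eps$. The set $O_j$ is covered by $C2^{-j}h_j^{-d}$ cubes of side $h_j$. So Proposition \ref{P:content} and scaling give
\[ \Ex\sum_j\sup_{\eps>0}\eps^{-\gamma}\Leb(F_{h_j}^\eps\cap O_j)\le C\sum_j2^{-j}h_j^{-\gamma}<\infty . \]
The part of $\Gamma^\eps$ that lies in no $O_j$ with $\eps\le2^{-j-2}$ is within $4\eps$ of $K$, and has volume $O(\eps)=o(\eps^\gamma)$. Therefore $\eps^{-\gamma}\Leb(\Gamma^\eps)\to\MM(O)<\infty$ almost surely. This also bounds the upper box dimension by $D$, and proves (c).

Finally, a point of $O$ in a non-trivial component of the compact set $\Gamma$ lies in arbitrarily small non-trivial connected subsets of $\Gamma$. It therefore lies in a non-trivial component of some $F_{h_j}$. Since $\dim_HK=d-1\le D'$, the bound in Theorem \ref{T:dust} holds here too. In either model, if $\Gamma$ were a countable union of connected sets, all but countably many of its points would lie in non-trivial components. That is impossible when $\dim_H\Gamma=D>D'$. \qed

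\section{Discussion}

\subsection{The value of the exponent}

We have characterized $\gamma$ through the leading eigenvalue of $P$, but have not computed it. Simulations by Barthelemy, reported in \cite{Aweb}, put the planar dimension near $1.26$, which would correspond to $\gamma\approx0.74$. The constants produced by our steering arguments are too small to give useful numerical bounds.

\subsection{The non-trivial components}

By (\ref{energy}) the measure $\MM$ gives no mass to sets of dimension less than $D$. So $\MM$-almost every boundary point is a component by itself. The components that separate the regions have a smaller dimension, which we have not identified. We also do not know whether, in the plane, each non-trivial component of a two-color boundary is a simple curve, as the simulations in \cite{BBCS} suggest.

\end{document}
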